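\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\un}{\mathsf{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{On the polynomial Zaremba conjecture over finite fields:\\ the sharp density theorem and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q\ge3$ be a fixed prime power. We prove that all but $O(q^{(1-c)n})$ monic polynomials of degree $n$ over $\F_q$ are denominators of reduced continued fractions with linear partial quotients, and we count these fractions for almost every denominator. The statement is false for $q=2$, so the density form of the sharp polynomial Zaremba conjecture is decided over every finite field. The saving $c$ can be taken to tend to $1/2$ as $q$ grows. The proof controls the relevant averaging operator by a compression of a Hecke operator, to which Drinfeld's theorem applies uniformly in the modulus. The full conjecture, which allows no exceptions, remains open. We give applications to tridiagonal matrices and to multiples of an arbitrary polynomial.
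\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Fix a prime power $q$, and write $\F=\F_q$ and $A=\F[t]$. Let $\M_n$ be the set of monic polynomials of degree $n$, and put $|f|=q^{\deg f}$. The Euler and M\"obius functions of $A$ are denoted by $\varphi$ and $\mu$. Moduli and divisors are always monic, and $\wp$ denotes a monic irreducible polynomial. The constants implied by $\lesssim$ and $O(\cdot)$ may depend on $q$.

For coprime $f\in\M_n$ and $g\in\M_{n-1}$, Euclid's algorithm expands $f/g$ as a continued fraction. Its partial quotients have positive degrees, which add up to $n$. The \emph{orthogonal multiplicity} of $f$ is
\[
 M(f):=\#\{g\in\M_{n-1}:\ (f,g)=1,\ \text{every partial quotient of $f/g$ has degree one}\}.
\]
Thus $M(f)>0$ exactly when $f$ is the characteristic polynomial of a tridiagonal matrix whose entries next to the diagonal are all nonzero.

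Zaremba conjectured that every positive integer is the denominator of a reduced fraction whose partial quotients are bounded by an absolute constant. The polynomial version was studied by Mesirov and Sweet \cite{MS} and by Niederreiter \cite{Ni}, in connection with linear complexity and pseudorandom numbers. Its sharp form goes back to Blackburn \cite{Bl}; see also \cite{Fr,Ma}.

\begin{conjecture}\label{conj}
If $q\ge3$, then $M(f)>0$ for every nonconstant monic $f\in\F_q[t]$.
\end{conjecture}

Blackburn \cite{Bl} proved this when $q\ge n(n+1)/2$, where $n=\deg f$. Friesen \cite{Fr} reduced the requirement to $q\ge2n$, and to $q\ge n$ for irreducible $f$. Over a fixed field, these theorems cover finitely many polynomials. The other known results concern special families, such as powers of linear polynomials \cite{Ni}, or use linear relations particular to characteristic two \cite{MS,La,Gi}. We know of no earlier result giving even a positive proportion of $\M_n$ for a fixed $q\ge3$.

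Our main result establishes the conjecture outside a set of exponentially small density.

\begin{theorem}\label{thm:main}
For every $q\ge3$ there is $c_q>0$ such that
\[
 \#\{f\in\M_n:M(f)=0\}\lesssim q^{(1-c_q)n}.
\]
The constants can be chosen so that $c_q\to1/2$ as $q\to\infty$.
\end{theorem}

Both the degree bound and the range of $q$ are sharp. A partial quotient cannot have degree below one. For $q=2$ there are only $2^n$ words of $n$ linear partial quotients, and reversing a word does not change its denominator. Hence at most $(1/2+o(1))2^n$ polynomials of degree $n$ occur. Much finer information on that case is given in \cite{Gi}.

Over the integers, Bourgain and Kontorovich \cite{BK} proved a density-one theorem with partial quotients at most $50$. Huang \cite{Hu}, building on Frolenkov and Kan \cite{FK}, lowered the bound to $5$; the bound $2$ is expected to suffice. The recent preprints \cite{Sh,Zh} treat every integer denominator, with a large absolute bound. Theorem~\ref{thm:main} is a density theorem for the smallest possible partial quotients.

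We deduce it from an asymptotic formula in mean square. Define
\[
 \Sing(f):=\frac{q}{q-1}\cdot\frac{\varphi(f)}{|f|},
 \qquad
 \lambda_q:=\frac{2q+1+\sqrt{8q+1}}{2q(q-1)}.
\]

\begin{theorem}\label{thm:variance}
For every $q\ge3$ there is $\rho_q<1$ such that
\[
 \frac1{q^n}\sum_{f\in\M_n}\left|\frac{M(f)}{(q-1)^{n-1}}-\Sing(f)\right|^2\lesssim n^2\rho_q^{\,n}.
\]
For $q\ge4$, one may take
\[
 \rho_q=\max\left\{\Big(\frac q{q-1}\Big)^{3/4}\lambda_q^{1/2},\ \frac{q^{3/2}}{(q-1)^2}\right\}.
\]
\end{theorem}

The exponential saving is strong enough to reach prime denominators.

\begin{corollary}\label{cor:primes}
Let $q\ge3$. All but an exponentially small proportion of the irreducible polynomials in $\M_n$ satisfy $M(f)>0$, and the same holds for primitive polynomials. In particular, for every large $n$, the group $\GL_n(\F_q)$ contains a tridiagonal matrix of order $q^n-1$. Moreover, let $J$ be a random $n\times n$ tridiagonal matrix with independent entries, uniform in $\F$ on the diagonal and uniform in $\F^\times$ next to it. Then
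\[
 \mathbb P\big(\det(tI-J)\text{ is irreducible}\big)=\frac{q}{(q-1)n}+O(q^{-cn})
\]
for some $c=c(q)>0$.
\end{corollary}

The operator bound also gives a statement with no exceptional set. It is an analogue of the modular Zaremba problem of Moshchevitin and Shkredov \cite{MoS}.

\begin{corollary}\label{cor:multiples}
Let $q\ge4$ and $\kappa>\log q/\log(1/\lambda_q)$. If $n$ is large in terms of $q$ and $\kappa$, then every $f\in\M_n$ has a monic multiple of positive orthogonal multiplicity in each degree $N\ge\kappa n$. The threshold for $\kappa$ tends to $1$ as $q\to\infty$.
\end{corollary}

\subsection{Main ideas}

The starting point is the method of Pham and Xue \cite{PX}, developed for the spherical restriction problem in $\F_p^4$. They bound a weighted sum of unitary operators by realizing it as a compression of a Hecke operator over a rational function field. Drinfeld's theorem then gives a bound independent of the dimension and conductor of the representation. We need exactly this uniformity, for representations of level as large as $q^{n/2}$.

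\paragraph{The operator reduction.}
A continued fraction with linear partial quotients is a product of matrices
\[
 h(a,b)=\begin{pmatrix}t-a&-b\\1&0\end{pmatrix},\qquad a\in\F,\quad b\in\F^\times.
\]
The distribution of its denominator modulo $r$ is governed by powers of $T=\E_{a,b}\,\pi(h(a,b))$, where $\pi$ is a representation of $\GL_2(A)$ of level $r$. These matrices generate a subgroup of infinite index, so $T$ is not a Hecke operator.

\paragraph{The Hecke compression.}
The quotient of the Bruhat--Tits tree by $\GL_2(A)$ is a ray. Linear partial quotients correspond to paths that stay on its first two vertices. We write $T$ in terms of the projections $P_0,P_1$ attached to those vertices. Their product is a compression of the Hecke operator at infinity, which gives
\[
 \|P_0P_1\|\le\frac2{\sqrt{q+1}}.
\]
For $q\ge4$, this yields $\|T^j\|\lesssim(j+1)\lambda_q^j$ for every modulus.

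\paragraph{The leading coefficients.}
The leading coefficients of the denominator are detected by characters ramified at infinity. For these, distinct partial quotients contribute orthogonal vectors, and each step gains a factor $q-1$. When $q\ge4$, the two operator bounds cover every frequency in the circle method.

\paragraph{The field with three elements.}
At $q=3$, the bound for $\|P_0P_1\|$ equals one. Its equality case gives a gap for each individual modulus. Applying the Hecke bound to product vectors $u\otimes\bar u$ gives a uniform gap in large dimension. A large sieve estimate handles the frequencies of largest height.

Section~2 fixes the conventions, and Section~3 proves the operator estimates. Theorem~\ref{thm:variance} is proved in Section~4, and its consequences in Section~5. Section~6 describes what is left open.

\subsection{Some remarks}

\paragraph{Origins of the tools.}
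Drinfeld's theorem was applied to these quotient graphs by Morgenstern \cite{Mo}, and to finite coset graphs by Li and Meemark \cite{LM}. The use of the circle method for continuants comes from \cite{BK}, and Lemma~\ref{lem:sieve} is modelled on the bilinear estimates in \cite{BK,FK}. Proposition~\ref{prop:twisted} is a concrete form of the familiar norm identity for the operator $U_p$ with ramified nebentypus \cite{AL}. The tensor-square argument follows ideas in \cite{CHH,SX}.

\paragraph{Relation to expansion in thin groups.}
The theorem in \cite{BK} rests on expansion results proved with additive combinatorics. Their published counterparts in positive characteristic \cite{Br,LS} restrict the characteristic and the modulus. The compression replaces this input, and its explicit constant is what allows small fields.

\section{Fourier and arithmetic preliminaries}

From now on, $q\ge3$, $Q=q(q-1)$ and $\Gamma=\GL_2(A)$. Let $K_\infty=\F((1/t))$, with uniformizer $\varpi=1/t$ and valuation ring $\OO$.

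\subsection{Words and matrices}

Let $(a_j,b_j)$, $j\ge1$, be independent and uniform in $\F\times\F^\times$. Put
\[
 \gamma_j=h(a_j,b_j)\cdots h(a_1,b_1),\qquad \mathbf e=(1,0)^{\mathsf T}.
\]
Then $\gamma_j\mathbf e=(f_j,f_{j-1})^{\mathsf T}$, where $f_{-1}=0$, $f_0=1$, and
\begin{equation}\label{eq:rec}
 f_j=(t-a_j)f_{j-1}-b_jf_{j-2}.
\end{equation}
The largest degree of an entry of $\gamma_j$ is $j$.

\begin{lemma}\label{lem:words}
Let $j\ge1$.
\begin{enumerate}
\item The column $\gamma_j\mathbf e$ takes each of its values with probability $(q-1)Q^{-j}$. For $f\in\M_n$,
\[
 F(f):=q^n\,\mathbb P(f_n=f)=\frac{M(f)}{(q-1)^{n-1}}.
\]
\item The first row of $\gamma_j$ takes each of its values with probability $Q^{-j}$. If $u\ne u'$ are two such values, then $\det(u,u')$ is nonzero and has degree at most $2j-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, Euclid's algorithm recovers all the parameters except $b_1$ from $(f_j,f_{j-1})$, and this pair does not depend on $b_1$. Conversely, every pair counted by $M(f)$ arises from such a recurrence. This proves the first part.

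If $(x,y)$ is the first row of $h(a_j,b_j)\cdots h(a_2,b_2)$, the first row of $\gamma_j$ is $((t-a_1)x+y,-b_1x)$. Here $x$ is monic and $\deg y<\deg x$. The row therefore determines $b_1,x,a_1,y$, and by induction the whole word. Its entries are coprime, of degrees $j$ and $j-1$, and the first is monic. Two such rows can be proportional only if they are equal.
\end{proof}

\subsection{Frequencies and the singular series}

Fix a nontrivial additive character of $\F$, and let $e(x)$ be its value on the coefficient of $t^{-1}$ in $x\in K_\infty$. For a function $G$ on $\M_n$, define
\[
 \widehat G(\theta)=q^{-n}\sum_{f\in\M_n}G(f)e(\theta f).
\]
In particular, $\widehat F(\theta)=\E\,e(\theta f_n)$. Call two frequencies equivalent if their difference is at distance less than $q^{-n}$ from $A$. The modulus of $\widehat G$ is constant on each class, and Parseval's identity reads
\[
 q^{-n}\sum_f|G(f)|^2=\sum_{\text{classes}}|\widehat G(\theta)|^2.
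\]

Put $m=\lfloor n/2\rfloor$, $\mathcal B_0=\{0\}$, and
\[
 \mathcal B_k=\{t^{-n-1}(c_1t+\dots+c_kt^k):c_i\in\F,\ c_k\ne0\},\qquad k\ge1.
\]
Dirichlet's approximation theorem gives $|r\theta-\ell|<q^{-m}$ for some coprime $\ell,r$ with $\deg r\le m$. Thus every class has a representative
\begin{equation}\label{eq:farey}
 \theta=\frac\ell r+\beta,\qquad (\ell,r)=1,\quad \deg\ell<\deg r=R,\quad \beta\in\mathcal B_k,\quad R+k\le\frac{n+1}2.
\end{equation}
Reduced fractions with $\deg\ell<\deg r\le m$ are pairwise inequivalent. We represent their classes by the fractions themselves, and choose one representative with $k\ge1$ in every other class. Let $\Theta(R,k)$ be the set of representatives with given $R$ and $k$.

Let $X_r$ be the set of primitive vectors in $(A/r)^2$. Its size is
\[
 J(r)=|r|^2\prod_{\wp\mid r}(1-|\wp|^{-2})\gtrsim|r|^2.
\]
The group $\SL_2(A)$ surjects onto $\SL_2(A/r)$ and is transitive on $X_r$. Define
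\[
 E(R,0)=\sum_{\ell/r\in\Theta(R,0)}\Big|\widehat F\Big(\frac\ell r\Big)-\frac{\mu(r)}{J(r)}\Big|^2,
 \qquad
 E(R,k)=\sum_{\theta\in\Theta(R,k)}|\widehat F(\theta)|^2\quad(k\ge1).
\]

\begin{lemma}\label{lem:parseval}
We have
\[
 q^{-n}\sum_{f\in\M_n}|F(f)-\Sing(f)|^2\lesssim q^{-n/2}+\sum_{R+k\le(n+1)/2}E(R,k).
\]
\end{lemma}

\begin{proof}
Let $c_r(f)=\sum_{(\ell,r)=1}e(-\ell f/r)$, where $\ell$ runs modulo $r$. This sum is multiplicative in $r$, and $c_\wp(f)$ equals $|\wp|-1$ if $\wp\mid f$ and $-1$ otherwise. Since $\prod_\wp(1-|\wp|^{-2})^{-1}=q/(q-1)$, the Euler product gives
\[
 \Sing(f)=\sum_r\frac{\mu(r)}{J(r)}c_r(f).
\]
Let $\Sing_m$ be the part of the series with $\deg r\le m$. Its transform is $\mu(r)/J(r)$ at the fractions in $\Theta(R,0)$ and vanishes on all other classes. Hence the mean square of $F-\Sing_m$ equals $\sum E(R,k)$.

For squarefree $r$, we have $|c_r(f)|\le|(r,f)|$. Therefore,
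\[
 |\Sing(f)-\Sing_m(f)|\lesssim\sum_{d\mid f}|d|^{-1}\sum_{\deg s>m-\deg d}|s|^{-2}
 \lesssim q^{-m}\sum_{d\mid f}1\lesssim q^{-n/4},
\]
by the divisor bound.
\end{proof}

\begin{lemma}\label{lem:primitive}
Let $s\mid r$ and $(\ell,r)=1$. If $g$ is a function on $(A/s)^2$, then
\[
 \sum_{z\in X_r}g(z)e(\ell z_1/r)=O_s(\|g\|_\infty).
\]
For $g=1$, the sum equals $\mu(r)$.
\end{lemma}

\begin{proof}
Detect primitivity by $\sum_{d\mid r}\mu(d)\mathbf 1_{d\mid z}$. The function $g(z)\mathbf 1_{d\mid z}$ is periodic modulo $\operatorname{lcm}(d,s)$, so its contribution vanishes unless $\operatorname{lcm}(d,s)=r$. In that case $r/d$ divides $s$. There are $O_s(1)$ such $d$, each contributing at most $|s|^2$ terms. For $s=1$, only $d=r$ and $z=0$ remain.
\end{proof}

\subsection{The Hecke operator at infinity}

Let $\mathcal T$ be the $(q+1)$-regular Bruhat--Tits tree of $\mathrm{PGL}_2(K_\infty)$. Its adjacency operator $H$ is the Hecke operator at infinity. By \cite[Chapter~II, \S1.6]{Se}, the classes $o_j$ of the lattices $t^j\OO\oplus\OO$, $j\ge0$, form a ray which is a fundamental domain for $\Gamma$. Their stabilizers are
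\[
 \Gamma_0=\GL_2(\F),\qquad
 \Gamma_j=\left\{\begin{pmatrix}\alpha&x\\0&\delta\end{pmatrix}:\alpha,\delta\in\F^\times,\ \deg x\le j\right\}\quad(j\ge1).
\]
If $B=\Gamma_0\cap\Gamma_1$, then $|\Gamma_0|=(q+1)|B|$ and $|\Gamma_j|=q^j|B|$ for $j\ge1$. Write $\Gamma(r)$ for the kernel of reduction modulo a nonconstant $r$.

Our arithmetic input is the following form of the Ramanujan bound.

\begin{theorem}[Drinfeld]\label{thm:drinfeld}
Weight each vertex of $\Gamma(r)\backslash\mathcal T$ by the reciprocal of the order of its stabilizer. On the resulting $L^2$ space, $H$ has norm at most $2\sqrt q$ on the orthogonal complement of the constant function and the parity function.
\end{theorem}

This space embeds in the automorphic $L^2$ space of $\GL_2$ over $\F(t)$, with maximal level at infinity. The cuspidal spectrum is tempered by \cite{Dr}, and the continuous spectrum is unitarily induced. The residual spectrum consists of characters of the determinant \cite{Fl}, which restrict to the two excluded functions. See \cite{Mo} and \cite[Section~2.3]{PX}.

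A \emph{congruence representation} is a finite-dimensional unitary representation $(\pi,V)$ of $\Gamma$ which is trivial on some $\Gamma(r)$. Let $P_j$ be the orthogonal projection onto the vectors fixed by $\Gamma_j$. Let $\mathcal H_\pi$ be the space of $\Gamma$-equivariant maps $\Phi:\mathcal T\to V$ with
\[
 \|\Phi\|^2=\sum_{j\ge0}|\Gamma_j|^{-1}\|\Phi(o_j)\|^2<\infty.
\]
The values $\Phi(o_j)\in P_jV$ can be prescribed independently, and
\begin{equation}\label{eq:H}
 (H\Phi)(o_0)=(q+1)P_0\Phi(o_1),\qquad
 (H\Phi)(o_j)=qP_j\Phi(o_{j-1})+\Phi(o_{j+1})\quad(j\ge1).
\end{equation}

\begin{proposition}\label{prop:hecke}
If a congruence representation $\pi$ has no nonzero invariant vector, then $\|H\|\le2\sqrt q$ on $\mathcal H_\pi$.
\end{proposition}

\begin{proof}
Up to a constant factor in the norm, $\mathcal H_\pi$ is a subspace of $L^2(\Gamma(r)\backslash\mathcal T)\otimes V$. The group $\Gamma$ preserves the parity of vertices. The integrals of $\Phi$ against the two excluded functions are therefore invariant vectors of $V$, and so they vanish. Apply Theorem~\ref{thm:drinfeld} to each coordinate of $\Phi$.
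\end{proof}

\section{Hecke compressions and operator estimates}

For a unitary representation $\pi$ of $\Gamma$, put $T=\E_{a,b}\,\pi(h(a,b))$. Then $\E\,\pi(\gamma_j)=T^j$. We write
\[
 \un(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
 \un^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad
 w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
so that $h(a,b)=\un(t)\,\un(-a)\,w\,\diag(1,b)$.

\subsection{The compression to the first vertices}

\begin{lemma}\label{lem:compression}
Let $\pi$ be a congruence representation with no nonzero invariant vector. For every $y$ fixed by $\Gamma_1$,
\begin{equation}\label{eq:compression}
 (q+1)\|P_0y\|^2+\|P_2y\|^2\le4\|y\|^2.
\end{equation}
In particular, $\|P_0P_1\|^2\le4/(q+1)$.
\end{lemma}

\begin{proof}
Let $\Phi\in\mathcal H_\pi$ equal $y$ at $o_1$ and zero at the other vertices of the ray. By \eqref{eq:H}, the function $H\Phi$ equals $(q+1)P_0y$ at $o_0$ and $qP_2y$ at $o_2$, and vanishes elsewhere on the ray. Thus,
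\[
 |B|\,\|H\Phi\|^2=(q+1)\|P_0y\|^2+\|P_2y\|^2,\qquad |B|\,\|\Phi\|^2=q^{-1}\|y\|^2.
\]
Proposition~\ref{prop:hecke} gives the inequality.
\end{proof}

\subsection{Powers of the averaging operator}

\begin{proposition}\label{prop:powers}
Let $\pi$ be a finite-dimensional unitary representation of $\Gamma$ with $\|P_0P_1\|^2\le\sigma<1$. There is $\lambda=\lambda(q,\sigma)<1$ such that
\[
 \|T^j\|\lesssim(j+1)\lambda^j\qquad(j\ge0),
\]
uniformly in $\pi$. If $q\ge4$ and $\pi$ is a congruence representation with no nonzero invariant vector, this holds with $\lambda=\lambda_q$.
\end{proposition}

\begin{proof}
We may assume that the scalar matrices act by a character $\omega$ of $\F^\times$, and we omit $\pi$ from the notation. Let $P_U,P_D,P_{D'}$ be the averages over the groups
\[
 U=\{\un(a):a\in\F\},\qquad D=\{\diag(1,b):b\in\F^\times\},\qquad D'=\{\diag(b,1):b\in\F^\times\}.
\]
Then $T=\un(t)P_UwP_D$ and $wP_D=P_{D'}w$. Also, $P_U$ commutes with $P_D$, $P_{D'}$ and $\un(t)$. Consequently, for $j\ge1$,
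\begin{equation}\label{eq:XY}
 T^j=\un(t)(YX)^{j-1}P_UwP_D,\qquad X=P_D\un(t)P_{D'},\quad Y=P_{D'}P_UwP_UP_D.
\end{equation}

Suppose first that $\omega\ne1$. The matrix $\diag(1,b)$ acts by $\omega(b)$ on the range of $P_{D'}$, so
\[
 X=\frac1{q-1}\sum_{b\ne0}\omega(b)\,\un(t/b)P_{D'}.
\]
On each eigenspace of the group $\{\un(ct):c\in\F\}$, the sum over $b$ is a Gauss sum or zero. Hence $\|X\|\le\sqrt q/(q-1)$.

If $v$ is fixed by $U$ and $D$, then $\|P_Uwv\|^2=q^{-1}\sum_{s\in\F}\langle\un^-(s)v,v\rangle$. For $s\ne0$, we have
\[
 \un^-(s)=\un(1/s)\,w\,\diag(s,1/s)\,\un(1/s),
\]
so the corresponding term is $\omega(s)\langle wv,v\rangle$. These terms sum to zero. Thus $\|Y\|\le q^{-1/2}$, and $\|T^j\|\le(q-1)^{1-j}$.

Now suppose that $\omega=1$. Then $P_UP_D=P_UP_{D'}$ is the projection $P_B$ onto the space $V^B$ of $B$-fixed vectors. The last factor $P_UwP_D$ in \eqref{eq:XY} has range in $V^B$. On this space, $X=P_B\un(t)P_B$ and $Y=P_BwP_B$. The decompositions $\Gamma_0=B\sqcup BwB$ and $\Gamma_1=B\sqcup B\un(t)B$ give
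\[
 Q\,YX=\big((q+1)P_0-I\big)\big(qP_1-I\big)\qquad\text{on }V^B.
\]
Split $V^B$ orthogonally into subspaces of dimension at most two which are irreducible under the pair $P_0,P_1$. The projections have no common fixed vector. On a one-dimensional subspace, $Q\,YX$ is therefore $1$, $-q$ or $-(q-1)$.

On a two-dimensional subspace, both projections have rank one and $0\le\operatorname{tr}P_0P_1\le\sigma$. The characteristic polynomial of $Q\,YX$ is $x^2-\tau x+Q$, where
\[
 1-2q\le\tau\le q(q+1)\sigma-2q+1<Q+1.
\]
Nonreal roots have modulus $\sqrt Q$, and negative roots have modulus at most $q$. When the roots are positive, the larger one increases with $\tau$ and reaches $Q$ only at $\tau=Q+1$.

All the eigenvalues thus have modulus at most some $z=z(q,\sigma)$ with $q\le z<Q$. Triangularizing each block gives $\|(YX)^j\|\lesssim(j+1)(z/Q)^j$. Since $z/Q\ge1/(q-1)$, we may take $\lambda=z/Q$ in both cases.

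For the last assertion, Lemma~\ref{lem:compression} allows $\sigma=4/(q+1)$. Then $\tau\le2q+1$, and $z=(2q+1+\sqrt{8q+1})/2$.
\end{proof}

\subsection{Characters ramified at infinity}

For $k\ge0$, let $\mathcal G_k=(1+\varpi\OO)/(1+\varpi^{k+1}\OO)$. A character $\chi$ of $\mathcal G_k$, with $k\ge1$, is \emph{primitive} if the additive character $\psi_\chi(s)=\chi(1+s\varpi^k)$ of $\F$ is nontrivial. We extend $\chi$ multiplicatively by $\chi(t)=1$.

\begin{proposition}\label{prop:twisted}
For every finite-dimensional unitary representation $(\pi,V)$ of $\Gamma$ and every primitive character $\chi$ of $\mathcal G_k$,
\[
 \|\E\,\chi(f_n)\pi(\gamma_n)\|\le q^{k/2}(q-1)^{1-n}.
\]
\end{proposition}

\begin{proof}
Consider functions $G:\OO/\varpi^k\OO\to V$, with $\|G\|^2=\E_x\|G(x)\|^2$. Define
\[
 G_{a,b}(x)=\chi(y)\,\pi(h(a,b))^{-1}G(1/y),\quad y=t-a-bx,\qquad \mathcal LG=\E_{a,b}\,G_{a,b}.
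\]
Regard $v\in V$ as a constant function. Dividing \eqref{eq:rec} by $f_{j-1}$ and iterating, we obtain
\[
 (\mathcal L^nv)(0)=\E\,\chi(f_n)\pi(\gamma_n)^{-1}v.
\]
Let $g_{s,c}=\left(\begin{smallmatrix}1&0\\s&c\end{smallmatrix}\right)$, where $s\in\F$ and $c\in\F^\times$. Since $h(a,b)g_{s,c}=h(a+bs,bc)$, every function in the range of $\mathcal L$ satisfies
\begin{equation}\label{eq:equivariant}
 G(s+cx)=\pi(g_{s,c})G(x).
\end{equation}
We claim that $\|\mathcal LG\|\le\|G\|/(q-1)$ for all $G$ satisfying \eqref{eq:equivariant}.

The shift $x\mapsto x+s\varpi^{k-1}$ leaves $G(1/y)$ unchanged and multiplies $\chi(y)$ by $\psi_\chi(-bs)$. Hence $G_{a,b}$ and $G_{a',b'}$ are orthogonal when $b\ne b'$.

Let $k\ge2$ and $a\ne a'$, and put $y'=t-a'-bx$. The shift $x\mapsto x+s\varpi^{k-2}$ leaves both $G(1/y)$ and $G(1/y')$ unchanged. With $\delta=bs\varpi^{k-2}$, it multiplies $y/y'$ by
\[
 \frac{1-\delta/y}{1-\delta/y'}\equiv1+bs(a'-a)\varpi^k\pmod{\varpi^{k+1}}.
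\]
The inner product $\langle G_{a,b},G_{a',b}\rangle$ is therefore unchanged on multiplication by $\psi_\chi(bs(a'-a))$, for every $s$. It must be zero, so all $Q$ functions $G_{a,b}$ are orthogonal.

For uniform $x\in\OO$, the element $1/y$ is uniform in the ball $\varpi+\varpi^2\OO$. The maps $x\mapsto s+cx$ send this ball to $Q$ disjoint balls, each of measure $q^{-2}$. By \eqref{eq:equivariant},
\[
 \|\mathcal LG\|^2=\frac1Q\,\E_{x\in\varpi+\varpi^2\OO}\|G(x)\|^2\le\frac{q^2}{Q^2}\|G\|^2.
\]
This is the claim for $k\ge2$.

For $k=1$, we have $G(1/y)=G(0)$ and
\[
 (\mathcal LG)(x)=\E_b\,\psi_\chi(-bx)\,\pi(h(0,b))^{-1}\Pi\,G(0),
 \qquad \Pi=\E_a\,\psi_\chi(-a)\pi(\un(a)).
\]
Here $\Pi$ projects onto a nontrivial eigenspace of $U$. By \eqref{eq:equivariant}, the vector $G(0)$ has norm $\|G\|$ and is fixed by $D$. Since $D$ permutes the $q-1$ nontrivial characters of $U$ transitively, $\|\Pi G(0)\|^2\le\|G\|^2/(q-1)$. Orthogonality in $b$ supplies the other factor $1/(q-1)$, proving the claim.

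Finally, $\|\mathcal Lv\|\le\|v\|$ and $\|G(0)\|\le q^{k/2}\|G\|$. This bounds $\E\,\chi(f_n)\pi(\gamma_n)^{-1}$. Replace $\chi$ by $\bar\chi$ and take the adjoint.
\end{proof}

\subsection{The field with three elements}

We let $\Gamma$ act on $\ell^2(X_r)$ by permutations.

\begin{proposition}\label{prop:three}
Let $q=3$. There are a modulus $r_0$ and a constant $\lambda_0<1$ with the following property. Given $r$, put $s=(r,r_0)$, and let $V'\subseteq\ell^2(X_r)$ consist of the functions that factor through $X_s$. Then, uniformly in $r$,
\[
 \|T^j\|\lesssim\lambda_0^j\quad\text{on the mean-zero part of }V',
 \qquad
 \|T^j\|\lesssim(3/4)^j\quad\text{on }(V')^\perp.
\]
\end{proposition}

\begin{proof}
\emph{A fixed modulus.}
Let $\Omega\subseteq X_s$ be the orbit of $\mathbf e$ under the group generated by $\Gamma_0$ and $\Gamma_1$. Put $y=\mathbf 1_\Omega-|\Omega|/J(s)$. This function has mean zero and is fixed by both groups. Since $q+1=4$, inequality \eqref{eq:compression} forces $P_2y=0$.

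On the other hand, $\Gamma_2\mathbf e=\F^\times\mathbf e\subseteq\Omega$, so $(P_2y)(\mathbf e)=1-|\Omega|/J(s)$. Hence $\Omega=X_s$. It follows that $\|P_0P_1\|<1$ on the mean-zero functions on $X_s$. Proposition~\ref{prop:powers} gives exponential decay for each fixed $s$.

\emph{Representations of large dimension.}
Let $\pi$ be an irreducible congruence representation of dimension $N$. Let $\mathcal S_L$ be the set of $\gamma\in\Gamma$ whose entries have largest degree $L$. Equivalently, $\gamma o_0$ is at distance $2L$ from $o_0$, so $|\mathcal S_L|\lesssim q^{2L}$. For unit vectors $u,v$, Cauchy--Schwarz and Lemma~\ref{lem:words} give
\begin{equation}\label{eq:tensor}
 |\langle T^Lu,v\rangle|^2\le Q^{-L}\sum_{\gamma\in\mathcal S_L}|\langle\pi(\gamma)u,v\rangle|^2
 =Q^{-L}\sum_{\gamma\in\mathcal S_L}\big\langle(\pi\otimes\bar\pi)(\gamma)(u\otimes\bar u),v\otimes\bar v\big\rangle.
\end{equation}
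By Schur's lemma, the invariant line of $\pi\otimes\bar\pi$ contributes $|\mathcal S_L|/N$ to the sum. Let $\pi'$ be its orthogonal complement.

The operator $H_j$ that sums over vertices at distance $j\ge1$ is a polynomial in $H$. At $H=2\sqrt q\cos\vartheta$, its value is
\[
 q^{j/2}\,\frac{\sin(j+1)\vartheta-q^{-1}\sin(j-1)\vartheta}{\sin\vartheta}.
\]
Proposition~\ref{prop:hecke} therefore gives $\|H_{2L}\|\lesssim Lq^L$ on $\mathcal H_{\pi'}$. The compression of $H_{2L}$ to the vertex $o_0$ is $|\Gamma_0|^{-1}\sum_{\gamma\in\mathcal S_L}\pi'(\gamma)$, and this sum vanishes on $\ker P_0$. Thus \eqref{eq:tensor} yields
\[
 \|T^L\|^2\lesssim6^{-L}\big(9^L/N+L3^L\big).
\]
For $N\ge3^L$, the right side is $O(L2^{-L})$. We can therefore fix $L$ so that $\|T^L\|\le(3/4)^L$ whenever $N\ge3^L$.

\emph{Representations of small dimension.}
Let $\pi$ be a constituent of $\ell^2(X_r)$ of dimension less than $3^L$. Restrict it to a factor $\SL_2(A/\wp^i)$ of $\SL_2(A/r)$. Suppose that a character of $\{\un(x):x\in A/\wp^i\}$ of conductor $\wp^j$, $j\ge1$, occurs. Its orbit under the diagonal torus has $\varphi(\wp^j)/2$ elements, so $\varphi(\wp^j)<2\cdot3^L$. Let $r_0$ be the least common multiple of the finitely many prime powers satisfying this inequality. Then $\un(x)$ acts trivially whenever $s\mid x$.

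Over a local ring, the conjugates of the matrices $\un(x)$, with $x$ in an ideal $\mathfrak a$, generate the kernel of reduction modulo $\mathfrak a$ in $\SL_2$. For the unit ideal, this is generation by elementary matrices. For a proper ideal, use the lower--diagonal--upper factorization. The diagonal matrices are obtained by factoring $\un(1)\un^-(x)\un(-1)$, whose upper-left entry is $1+x$.

Hence $\pi$ is trivial on the kernel of $\SL_2(A/r)\to\SL_2(A/s)$. The orbits of this kernel are the fibers of $X_r\to X_s$, so $\pi$ lies in $V'$. Every constituent of $(V')^\perp$ thus has dimension at least $3^L$, and the second bound follows. The first follows from the first step, because $r_0$ has finitely many divisors.
\end{proof}

\section{Fourier estimates and the mean square}

For a function $p$ on $X_r$, extended by zero to $(A/r)^2$, write $\widetilde p(\xi)=\sum_zp(z)e(\xi\cdot z/r)$. Then
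\begin{equation}\label{eq:plancherel}
 \sum_{\xi\in(A/r)^2}|\widetilde p(\xi)|^2=|r|^2\|p\|_2^2.
\end{equation}
In this section, $\pi$ is the permutation representation on $\ell^2(X_r)$.

\subsection{Frequencies away from the fractions}

\begin{lemma}\label{lem:ramified}
For $k\ge1$, we have $E(R,k)\lesssim q^{3R+2k}(q-1)^{-2n}$.
\end{lemma}

\begin{proof}
For $\beta\in\mathcal B_k$, the value $e(\beta f)$ depends only on the class of $f/t^n$ in $\mathcal G_k$. These functions form an orthonormal basis for the orthogonal complement of $L^2(\mathcal G_{k-1})$ in $L^2(\mathcal G_k)$. The primitive characters form another such basis. Hence,
\[
 \sum_{\beta\in\mathcal B_k}|\widehat F(\ell/r+\beta)|^2
 =\sum_{\chi\ \mathrm{primitive}}\big|\E\,\chi(f_n)e(\ell f_n/r)\big|^2.
\]
The expectation on the right is $\widetilde p_\chi(\ell,0)$, where $p_\chi=\E\,\chi(f_n)\pi(\gamma_n)\delta_{\mathbf e}$. By \eqref{eq:plancherel} and Proposition~\ref{prop:twisted},
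\[
 \sum_\ell|\widetilde p_\chi(\ell,0)|^2\lesssim q^{2R+k}(q-1)^{-2n}.
\]
There are at most $q^k$ characters and $q^R$ moduli.
\end{proof}

\subsection{Frequencies at the fractions}

We next use injectivity at both ends of the word, and the operator bound on the letters in between.

\begin{lemma}\label{lem:unramified}
Let $R\le n/2$. Then
\[
 E(R,0)\lesssim
 \begin{cases}
 n^2\Big(\dfrac q{q-1}\Big)^{3R/2}\lambda_q^{2n-3R},&q\ge4,\\[3mm]
 (3/2)^{3R/2}(3/4)^{2n-3R}+\lambda_0^{2n},&q=3.
 \end{cases}
\]
\end{lemma}

\begin{proof}
Since $E(0,0)=0$, assume that $R\ge1$, and fix $r\in\M_R$. For $q\ge4$, let $V'$ be the space of constants and put $\lambda=\lambda_q$. For $q=3$, take $V'$ from Proposition~\ref{prop:three} and put $\lambda=3/4$.

The law of $\gamma_j\mathbf e$ modulo $r$ is $p_j=T^j\delta_{\mathbf e}$. Write $p_j=p_j'+p_j''$, with $p_j'\in V'$ and $p_j''\perp V'$. Then
\[
 \widehat F(\ell/r)=\widetilde{p_n'}(\ell,0)+\widetilde{p_n''}(\ell,0).
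\]
For $q\ge4$, the first term equals $\mu(r)/J(r)$ by Lemma~\ref{lem:primitive}. For $q=3$, we have $p_n'=(1+g)/J(r)$, where $g$ is defined modulo $(r,r_0)$ and $\|g\|_\infty\lesssim\lambda_0^n$. The same lemma gives
\[
 \widetilde{p_n'}(\ell,0)=\frac{\mu(r)}{J(r)}+O(\lambda_0^nq^{-2R}).
\]
Summed over at most $q^{2R}$ fractions, the square of this error is $O(\lambda_0^{2n})$.

For the second term, put $L=\lfloor R/2\rfloor$. Let $u$ be the first row of the product of the last $L$ matrices in $\gamma_n$. Then
\[
 \widetilde{p_n''}(\ell,0)=\E_u\,\widetilde{p''_{n-L}}(\ell u).
\]
Suppose that $\ell u\equiv\ell'u'\pmod r$, with $\ell,\ell'$ units. Then $r\mid\det(u,u')$. Lemma~\ref{lem:words} gives $u=u'$, and primitivity of $u$ gives $\ell\equiv\ell'$. By Cauchy--Schwarz and \eqref{eq:plancherel},
\[
 \sum_{(\ell,r)=1}|\widetilde{p_n''}(\ell,0)|^2\le Q^{-L}q^{2R}\|p''_{n-L}\|_2^2.
\]
The pair $(f_R,f_{R-1})$ is determined by its residue modulo $r$, because $f_R$ is monic of degree $R$. Thus $\|p_R\|_2^2\lesssim Q^{-R}$. Also, $p''_{n-L}=T^{n-L-R}p_R''$.

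For $q\ge4$, Proposition~\ref{prop:powers} now bounds the last display by a constant times
\[
 n^2q^{2R}Q^{-3R/2}\lambda^{2n-3R}
 =n^2q^{-R}\Big(\frac q{q-1}\Big)^{3R/2}\lambda^{2n-3R}.
\]
For $q=3$, Proposition~\ref{prop:three} gives the same bound without the factor $n^2$. Summing over the $q^R$ moduli completes the proof.
\end{proof}

\subsection{A large sieve estimate}

The next bound is needed only for $q=3$.

\begin{lemma}\label{lem:sieve}
If $2\le R+k\le(n+1)/2$, then
\[
 E(R,k)\lesssim\Big(\frac q{q-1}\Big)^nq^{-(R+k)}.
\]
\end{lemma}

\begin{proof}
Put $L=\lfloor(R+k)/2\rfloor$. Write $f_n=u\cdot v$, where $v=\gamma_{n-L}\mathbf e$ and $u$ is the first row of the product of the last $L$ matrices. Then
\[
 \widehat F(\theta)=\E_u\Psi(\theta u),\qquad \Psi(\xi)=\E_v\,e(\xi\cdot v).
\]
The function $\Psi$ is constant on the cosets of $A^2+\{|\xi|\le q^{L-n-2}\}$, which we call cells. Parseval's identity and Lemma~\ref{lem:words} give
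\[
 \sum_{\text{cells}}|\Psi|^2\lesssim q^{2(n-L)}Q^{-(n-L)}.
\]

We show that distinct pairs $(\theta,u)$, with $\theta\in\Theta(R,k)$, give distinct cells. Let $\|x\|$ denote the distance from $x$ to $A$. Suppose that $\theta u$ and $\theta'u'$ lie in the same cell. Write $\theta'=\ell'/r'+\beta'$ and $\Delta=\det(u,u')$. Taking the determinant with $u$ gives
\[
 \|\theta'\Delta\|\le q^{2L-n-2}.
\]
Since $\deg\Delta\le2L-1$, we also have $|\beta'\Delta|\le q^{k+2L-n-2}<q^{-R}$. Hence $\|\ell'\Delta/r'\|<q^{-R}$, so $r'\mid\Delta$.

If $k=0$, then $\deg\Delta\le2L-1<R$. If $k\ge1$, then $|\beta'\Delta|=\|\theta'\Delta\|$ and $|\beta'|=q^{k-n-1}$, which gives $\deg\Delta\le2L-k-1<R$. In both cases $\Delta=0$, and so $u=u'$.

Let $\delta\equiv\theta-\theta'\pmod A$, with $|\delta|<1$. The entries of $u$ satisfy a B\'ezout identity with coefficients of degree at most $L$. Therefore $|\delta|\le q^{2L-n-2}$, and $|\delta u|<1$. It follows that $|\delta|q^L\le q^{L-n-2}$. Thus $\theta$ and $\theta'$ are equivalent, and hence equal.

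Cauchy--Schwarz in $u$ now gives
\[
 \sum_{\theta\in\Theta(R,k)}|\widehat F(\theta)|^2\le Q^{-L}\sum_{\text{cells}}|\Psi|^2
 \lesssim\Big(\frac q{q-1}\Big)^nq^{-2L}.
\]
When $k=0$, the terms $\mu(r)/J(r)$ contribute a further $O(q^{-2R})$, which is smaller.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
We may assume that $n$ is large. By Lemma~\ref{lem:parseval}, it suffices to bound the sum of the $E(R,k)$.

Let $q\ge4$. Lemmas~\ref{lem:ramified} and~\ref{lem:unramified} give
\[
 \sum_{R+k\le(n+1)/2}E(R,k)\lesssim
 \Big(\frac{q^{3/2}}{(q-1)^2}\Big)^n+n^2\Big(\Big(\frac q{q-1}\Big)^{3/4}\lambda_q^{1/2}\Big)^n.
\]
Both bases decrease with $q$. At $q=4$, they equal $8/9$ and $0.972\ldots$. Thus $\rho_q<1$. Since $\rho_q\ge q^{-1/2}$, the remaining term in Lemma~\ref{lem:parseval} is absorbed.

Let $q=3$. For $R+k\le3n/8$, the same two lemmas give
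\[
 E(R,k)\lesssim\Big(\frac{3^9}{4^8}\Big)^{n/8}+\Big(\frac{3^{23}}{2^{37}}\Big)^{n/16}+\lambda_0^{2n}.
\]
For $R+k>3n/8$, Lemma~\ref{lem:sieve} gives
\[
 E(R,k)\lesssim\Big(\frac32\Big)^n3^{-3n/8}=\Big(\frac{3^5}{2^8}\Big)^{n/8}.
\]
Each base is less than one, and there are $O(n^2)$ pairs $(R,k)$.
\end{proof}

\section{Exceptional denominators and applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Mertens' estimate gives $\varphi(f)/|f|\gtrsim1/n$ for $f\in\M_n$. Each $f$ with $M(f)=0$ therefore contributes $\gtrsim n^{-2}$ to the sum in Theorem~\ref{thm:variance}. The number of such polynomials is $O(n^4(q\rho_q)^n)$. The explicit formula for $\rho_q$ gives $q\rho_q=\sqrt q+O(1)$ as $q\to\infty$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primes}]
There are $\gtrsim q^n/n^2$ primitive polynomials in $\M_n$, and all are irreducible. The first statements follow from Theorem~\ref{thm:main}. A matrix with primitive characteristic polynomial has order $q^n-1$.

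The leading principal minors of $tI-J$ satisfy \eqref{eq:rec}, where $b_j$ is the product of two opposite off-diagonal entries. Hence $\det(tI-J)$ has the law of $f_n$. For any $\mathcal E\subseteq\M_n$, Theorem~\ref{thm:variance} and Cauchy--Schwarz give
\[
 \mathbb P(f_n\in\mathcal E)=q^{-n}\sum_{f\in\mathcal E}\Sing(f)+O(n\rho_q^{n/2}).
\]
Take $\mathcal E$ to be the set of irreducible polynomials. It has $q^n/n+O(q^{n/2})$ elements, and $\Sing(f)=\frac q{q-1}(1-q^{-n})$ on it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multiples}]
The projective line $\mathbb P^1(A/f)=X_f/(A/f)^\times$ has $O(nq^n)$ points, and $\Gamma$ acts transitively on it. We have $f\mid f_N$ precisely when $\gamma_N\mathbf e$ represents $[0:1]$. Proposition~\ref{prop:powers}, applied to the mean-zero functions on this line, gives
\[
 \mathbb P(f\mid f_N)=\frac1{|\mathbb P^1(A/f)|}+O(N\lambda_q^N).
\]
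Since $\lambda_q^\kappa<q^{-1}$, the right side is positive for all $N\ge\kappa n$ once $n$ is large. Finally, $q\lambda_q\to1$ as $q\to\infty$.
\end{proof}

\section{Further remarks}

Theorem~\ref{thm:main} does not prove Conjecture~\ref{conj}. To exclude a single exceptional polynomial by a mean-square estimate, one would need the average in Theorem~\ref{thm:variance} to be of size about $q^{-n}$. Our bound is never smaller than $q^{-n/2}$. Improving the spectral radius in Proposition~\ref{prop:powers} would not remove this barrier, since $\lambda_q$ is already asymptotic to $1/q$ and the blocks in that proof have determinant $Q$. Further progress seems to require cancellation between different moduli.

For $q=2$, Mesirov and Sweet \cite{MS} conjectured that partial quotients of degree at most two always suffice. The corresponding paths stay on the first three vertices of the ray, so Proposition~\ref{prop:hecke} still gives a compression bound. We have not carried out the Fourier estimates for words with letters of different degrees, and we make no claim about that case.

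\begin{thebibliography}{99}
\small
\bibitem{AL} A. O. L. Atkin and W.-C. W. Li, Twists of newforms and pseudo-eigenvalues of $W$-operators, \emph{Invent. Math.} 48 (1978).
\bibitem{Bl} S. R. Blackburn, Orthogonal sequences of polynomials over arbitrary fields, \emph{J. Number Theory} 68 (1998).
\bibitem{BK} J. Bourgain and A. Kontorovich, On Zaremba's conjecture, \emph{Ann. of Math.} 180 (2014).
\bibitem{Br} H. Bradford, Expansion, random walks and sieving in $\SL_2(\F_p[t])$, \emph{Israel J. Math.} 215 (2016).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988).
\bibitem{Dr} V. G. Drinfeld, Proof of the Petersson conjecture for $\GL(2)$ over a global field of characteristic $p$, \emph{Funct. Anal. Appl.} 22 (1988).
\bibitem{Fl} Y. Z. Flicker, Eisenstein series and the trace formula for $\GL(2)$ over a function field, \emph{Doc. Math.} 19 (2014).
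\bibitem{Fr} C. Friesen, Rational functions over finite fields having continued fraction expansions with linear partial quotients, \emph{J. Number Theory} 126 (2007).
\bibitem{FK} D. A. Frolenkov and I. D. Kan, A strengthening of a theorem of Bourgain--Kontorovich II, \emph{Mosc. J. Comb. Number Theory} 4 (2014).
\bibitem{Hu} S. Huang, An improvement to Zaremba's conjecture, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{La} A. G. B. Lauder, Polynomials with odd orthogonal multiplicity, \emph{Finite Fields Appl.} 4 (1998).
\bibitem{LM} W.-C. W. Li and Y. Meemark, Ramanujan graphs on cosets of $\mathrm{PGL}_2(\F_q)$, \emph{Finite Fields Appl.} 11 (2005).
\bibitem{LS} B. Longo and A. Salehi Golsefidy, Toward super-approximation in positive characteristic, \emph{J. London Math. Soc.} 105 (2022).
\bibitem{Ma} F. Malagoli, Continued fractions in function fields: polynomial analogues of McMullen's and Zaremba's conjectures, arXiv:1704.02640.
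\bibitem{MS} J. P. Mesirov and M. M. Sweet, Continued fraction expansions of rational expressions with irreducible denominators in characteristic 2, \emph{J. Number Theory} 27 (1987).
\bibitem{Mo} M. Morgenstern, Ramanujan diagrams, \emph{SIAM J. Discrete Math.} 7 (1994).
\bibitem{MoS} N. G. Moshchevitin and I. D. Shkredov, On a modular form of Zaremba's conjecture, \emph{Pacific J. Math.} 309 (2020).
\bibitem{Gi} D. Niedbala Giraudin, The proportion of polynomials over $\F_2$ with positive orthogonal multiplicity, arXiv:2610.02352.
\bibitem{Ni} H. Niederreiter, Rational functions with partial quotients of small degree in their continued fraction expansion, \emph{Monatsh. Math.} 103 (1987).
\bibitem{PX} T. Pham and B. Xue, On the finite field spherical restriction conjecture in four dimensions: the sharp endpoint and applications, arXiv preprint, 2026.
\bibitem{SX} P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations, \emph{Duke Math. J.} 64 (1991).
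\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem{Sh} I. D. Shkredov, On some results of Korobov and Larcher and Zaremba's conjecture, arXiv:2603.14116.
\bibitem{Zh} X. Zhang, Expansion in $\SL_2(\mathbb Z/q\mathbb Z)$ and Zaremba's conjecture, arXiv:2605.02518.
\end{thebibliography}

\end{document}
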